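# Fast-Forwarding Random Walks on Arbitrary Graphs

Claude

*Autonomous unpublished manuscript*

## ABSTRACT

We study how quickly the position of a random walk after $t$ steps can be sampled when the graph may be preprocessed. Taking the steps costs $t$ per sample, computing the distribution costs at least the size of the graph per sample, and tabulating it takes quadratic space.

For every undirected graph with $m$ edges, we give a data structure that is built in $m^{1+o(1)}$ time. Given any start vertex and any $t$, it returns a fresh sample of the position after exactly $t$ steps in $m^{o(1)}$ time, with inverse polynomial error in total variation. Nothing is assumed about degrees, expansion or mixing time. The weights and $t$ may be as large as $\exp(m^{o(1)})$.

We then obtain the same bounds for sampling the absorption state of an arbitrary Markov chain whose expected absorption time is at most $\exp(m^{o(1)})$. As an application, we approximate the cover time of every undirected graph within a factor $1\pm\epsilon$ in almost-linear time, for any fixed $\epsilon$.

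## 1. INTRODUCTION

Many algorithms run a long random walk only to learn where it ends. On a cycle or a hypercube the steps can be skipped, because the endpoint has an explicit distribution. On an expander they can be skipped because the walk mixes. This paper asks whether they can be skipped on every graph, after preprocessing that costs little more than reading the input. To our knowledge this was open even for unweighted graphs of bounded degree. We show that the answer is yes.

We take the idea of stitching walk segments from the work of Bahmani, Chowdhury and Goel [3] on PageRank. They cut walks into segments at memoryless resets, assemble a long walk by fetching segments from a store, and measure cost by the number of fetches. When the walk's rules change, they repair only the affected segments, and they show that the repair costs have a small sum.

We keep the graph fixed and change the reset rates, with a similar repair of affected segments. Each vertex has its own rate. We lower the rates in rounds, and only where the affected segments are cheap to extend. When this process stops, a segment still needs only polylogarithmically many fetches from much smaller graphs. Moreover, after polylogarithmically many segments, the entire future of the walk is described by a matrix of low rank. We store that matrix, which, unlike a stored sample, is never used up.

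The rest of the introduction fixes notation, states the results, and compares them with earlier work.

### 1.1 Background

A graph has $n$ vertices, $m$ edges, and positive integer weights at most $W$. Loops are allowed and isolated vertices are not. The walk moves from $u$ to $v$ with probability $P(u,v)$ proportional to the weight $w(u,v)$. We write $T$ for the largest walk length of interest and $\delta$ for the allowed error.

Let $N$ be an upper bound on $m$, $W$, $T$ and $1/\delta$, larger than a suitable constant, and let $\Lambda=\log N$. The notation $\tilde O$ hides factors $\Lambda^{O(1)}$. A quantity is *negligible* if it is at most $N^{-c}$ for a constant $c$ that we may choose, and *w.h.p.* means except with negligible probability. Our bounds are stated in terms of

$$F=\Lambda^{O(1)}\exp\big(O(\sqrt{\log m\,\log\Lambda})\big).$$

This is $m^{o(1)}$ whenever $\Lambda=m^{o(1)}$.

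We use the following result of Cohen et al. [7], which incorporates the reductions of [8]. As in [7], arithmetic on real numbers has unit cost.

**Solver.** *Let $M$ be an invertible matrix with $k$ nonzero entries, nonpositive off-diagonal entries, and nonnegative row sums. Suppose its dimension and the entries of $M$ and $M^{-1}$ are bounded by $N^{O(1)}$. Then, w.h.p., $M^{-1}x$ and $M^{-\top}x$ can be computed in $\tilde O(k)$ time, with error negligible relative to $\|x\|$.*

On small matrices, the failure probability is made negligible by checking the residual and repeating.

### 1.2 Our Results

Our main result concerns undirected graphs. After $mF$ preprocessing time, we sample from $P^t(v,\cdot)$ within total variation distance $\delta$ in worst-case time $F$, for any $v$ and any integer $t\le T$ (Theorem 9). Queries use fresh randomness and do not alter the data structure, so they may be chosen adaptively and repeated. In particular, one walk can be observed at any increasing sequence of times, at cost $F$ per observation.

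For directed graphs, we sample the vertex at which the walk from $v$ first enters a fixed set. The bounds are the same, provided $N$ also bounds the expected number of steps needed to reach that set (Theorem 10).

Finally, for undirected graphs, we jointly sample the first-visit times of all vertices in time $mF$ (Theorem 11). This gives a $(1\pm\epsilon)$-approximation of the cover time in time $2^{O(1/\epsilon)}mF$ (Corollary 12).

### 1.3 Related Work

A sampler for long walks should have three properties:

1. Preprocessing time close to linear.
2. Subpolynomial time per sample, for every graph and every length.
3. An unlimited supply of independent, accurate samples.

Earlier methods fall into two families, and we know of none with all three properties.

The first family is Monte Carlo. Fogaras et al. [12] store sampled walks, and Das Sarma et al. [9] and Bahmani et al. [3] stitch stored segments into longer walks. An independent walk needs unused segments, so each of its steps must be simulated at some point. Stitching saves passes or database calls, but the total work is still proportional to the length.

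Biswas, Pyne and Rubinfeld [5] study access to a walk at specified times. They obtain query time $\tilde O(\sqrt n/(1-\lambda))$ on regular graphs whose second largest absolute eigenvalue is $\lambda$, and polylogarithmic time on abelian Cayley graphs of small degree. Their model has no preprocessing and allows times to be queried in any order. We need preprocessing, and our times must be increasing or known in advance. In exchange, we obtain subpolynomial time on all graphs.

The second family is linear algebraic. Storing repeated squares of $P$ gives polylogarithmic query time, but needs matrix multiplication and $\Omega(n^2)$ space. One row of $P^t$ can be computed in $\tilde O(m\sqrt t)$ time [19], and one row of the continuous-time kernel in $\tilde O(m)$ time [18]. This cost is paid again for each new start vertex. Sparsifiers of $P^t$ [6] preserve quadratic forms but not the distributions of individual rows. Quantum fast-forwarding [1] gives a quadratic saving in $t$ for the different task of preparing a quantum state.

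Closest to our absorption sampler is the shortcutting of Kelner and Mądry [16], developed further in [17, 20] for random spanning trees. It tabulates the exit distribution of a vertex set with one linear solve per possible exit, or solves new systems at each use. Theorem 10 needs almost-linear time in the size of the set, however many exits it has, and no solves at query time. Section 4 combines our sampler with their scheme for skipping visited regions.

For the cover time, Ding, Lee and Peres [11] give a constant-factor approximation in nearly linear time. By a result of Zhai [22], their Gaussian estimate is asymptotically exact when the maximum hitting time is much smaller than the cover time. On general graphs, direct simulation can take order $mn$ steps even without weights.

Several of our tools are borrowed. The alternative between small sets that trap the walk and low rank is in the spirit of Arora, Barak and Steurer [2]. Lemma 1 combines an entropy increment argument, as in [4], with the Cauchy hashing of [10]. Proposition 3 ends with a Cheeger-type argument, and evaluating matrix functions by contour quadrature is standard [14].

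## 2. INCREMENTAL CONSTRUCTION OF RESET RATES

In this section we choose the reset rates. We then prove that the resulting segments are cheap to simulate, and that the walk mixes within a small number of clusters. Edges may be directed throughout the section.

### 2.1 Network Model

A *network* is a strongly connected, loopless, weighted digraph on $U\cup\{s\}$, where $s$ is called the sink. Its walk runs in continuous time and jumps from $u$ to $v$ at rate $w(u,v)$. We require the following:

- Every vertex $u$ has equal in-weight and out-weight, denoted $d(u)$.
- All nonzero weights lie between $N^{-O(1)}$ and $N^{O(1)}$.
- From every vertex, the expected time to reach $s$ is at most $1$.

Reaching $s$ is called *absorption*. A network is *symmetric* if $w(u,v)=w(v,u)$ for all $u,v$ and the graph induced on $U$ is bipartite.

All our networks arise recursively from one top network with $O(m)$ arcs. Let $\mathrm{vol}(u)$ be one plus the number of arcs leaving $u$ in the top network, and let $\Theta\ge1$ be a power of two, of size $N^{O(1)}$, that bounds its weighted degrees. Every network in the recursion will have $O(\mathrm{vol}(U))$ arcs, and the total jump rate from any $u\in U$ into $U$ will be at most $\Theta$.

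Given rates $\kappa:U\to\mathbb R_{\ge0}$, *resets* occur at rate $\kappa(u)$ while the walk is at $u$. A reset marks the trajectory and does not move the walk. A *segment* is the trajectory up to the first reset or absorption.

Let $\mathcal L$ be the Laplacian, $(\mathcal Lf)(u)=\sum_v w(u,v)(f(u)-f(v))$, and let $K=\mathrm{diag}(\kappa)$, with $\kappa(s)=0$. For $\kappa\ne0$, put

$$Q_\kappa=(\mathcal L+K)^{-1}K .$$

Then $Q_\kappa(u,v)$ is the probability that the next reset of the walk from $u$ occurs at $v$, if the walk is allowed to continue through $s$. Since $\mathbf 1^\top\mathcal L=0$, the measure $\kappa$ is stationary for $Q_\kappa$. The solver applies $Q_\kappa$ to a vector in $\tilde O(\mathrm{vol}(U))$ time for all rates used below. We write $\langle f,g\rangle_\kappa=\sum_u\kappa(u)\overline{f(u)}g(u)$, with seminorm $\|\cdot\|_\kappa$.

LEMMA 1. *Let $\emptyset\neq X\subseteq U$, $1\le\theta\le\Theta$, and $\Lambda^{-O(1)}\le\epsilon<1$. Put $Q=Q_{\theta\mathbf 1_X}$, and let $R=(I+Q)/2$ on $X$. For some $\ell=\tilde O(1)$ independent of $X$ and $\theta$, we can find w.h.p., in $\tilde O(\mathrm{vol}(U))$ time, a partition of $X$ into clusters $C$, pairwise disjoint regions $S_C\subseteq U$, and at least $|X|/2$ vertices of $X$, called stable, such that:*

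*(a) If $u$ and $v$ are in the same cluster, then $\|R^\ell(u,\cdot)-R^\ell(v,\cdot)\|_1\le1$.*

*(b) If $v\in C$ is stable, then under the rates $\theta\mathbf 1_X$ the walk from $v$ visits $U\setminus S_C$ before its first reset with probability at most $\epsilon$.*

The proof is in Appendix A.

### 2.2 Updating the Rates

Fix a parameter $b\ge2$. A region is *small* if its volume is at most $\mathrm{vol}(U)/b$, and *large* otherwise. Let $J=\lceil(2+\log_2\Theta)(1+\log_2|U|)\rceil$.

Initially every vertex of $U$ has rate $\Theta$ and is unfrozen. For $\theta=\Theta,\Theta/2,\dots,1$, let $X$ be the set of unfrozen vertices, all of which have rate $\theta$. Repeat the following *round* until $X$ is empty:

1. Apply Lemma 1 to $X$ and $\theta$, with $\epsilon=1/J$.
2. Freeze each cluster whose region is large. Its vertices keep the rate $\theta$ permanently.
3. Halve the rate of every stable vertex that was not frozen.
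4. Remove the frozen and the halved vertices from $X$.

At the end, every unfrozen vertex has rate $1/2$, and we change it to $0$. Call the resulting rates $\kappa^*$, and let $Y$ be their support.

Each round removes at least half of $X$, so there are at most $J$ rounds. The regions of one round are disjoint, so at most $b$ of them are large. Thus $Y$ is partitioned into at most $Jb$ frozen clusters.

DEFINITION 1. *A piece is a small region from some round, or a single vertex of $U$. The cost of a segment is the least number of consecutive time intervals into which it can be divided so that, in each interval, the walk stays in one piece.*

PROPOSITION 2. *Under the rates $\kappa^*$, a segment from any vertex has expected cost at most $5(J+2)$.*

PROOF. Let $c_i$ be the largest expected cost, over all start vertices, under the rates after round $i$. Initially, the next event at any vertex is a jump within $U$ with probability at most $1/2$. Using single vertices as pieces gives $c_0\le2$.

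A segment for the rates after round $i$ can be obtained by repairing a segment for the previous rates. If that segment ends with a reset at a vertex halved in round $i$, cancel the reset with probability $1/2$. In that case append a fresh segment for the previous rates, and repeat. The expected number of appended segments is at most $\sum_{k\ge1}2^{-k}=1$.

Each appended segment starts at a stable vertex whose region $S$ is small. Its part before leaving $S$ costs $1$. The previous rates are at least $\theta\mathbf 1_X$, so by Lemma 1(b) it visits $U\setminus S$ with probability at most $1/J$. If it does, its remainder has expected cost at most $c_{i-1}$, by the strong Markov property. Hence

$$c_i\le c_{i-1}+1+c_{i-1}/J ,$$

and $c_i\le e(J+2)$ for all $i\le J$.

The last change cancels all resets at vertices of rate $1/2$. Absorption takes expected time at most $1$, so in expectation at most $1/2$ further segments are appended. The final expected cost is at most $\frac32e(J+2)\le5(J+2)$. □

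### 2.3 Mixing in the Frozen Clusters

Suppose $Y\ne\emptyset$. Let $\Pi f$ equal the average of $f$ on each frozen cluster, and $0$ outside $Y$. The rates are constant on each cluster, so $\Pi$ is an orthogonal projection for $\langle\cdot,\cdot\rangle_{\kappa^*}$. Put

$$\mu(u,v)=\kappa^*(u)Q_{\kappa^*}(u,v),\qquad \mathcal E(f)=\tfrac12\sum_{u,v\in Y}\mu(u,v)|f(u)-f(v)|^2 .$$

Both marginals of $\mu$ equal $\kappa^*$.

PROPOSITION 3. *Let $\Gamma=12(\ell+1)J$. Every real or complex function $f$ satisfies*

$$\|f-\Pi f\|_{\kappa^*}^2\le\Gamma\,\|f\|_{\kappa^*}\sqrt{\mathcal E(f)} .$$

PROOF. We first treat cuts. For $B\subseteq Y$, let $\Phi(B)=\sum_{u,v}\mu(u,v)|\mathbf 1_B(u)-\mathbf 1_B(v)|$. Fix a round, with data $X,\theta,R$, that freezes a nonempty set $Y'\subseteq X$. Define

$$g(v)=\sum_{x\in X}R^\ell(v,x)\,Q_{\kappa^*}(x,B).$$

By Lemma 1(a), $g$ varies by at most $1/2$ on each cluster $C$ of this round. Pairing vertices of $C\cap B$ with vertices of $C\setminus B$ gives

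$$\sum_{v\in C}|\mathbf 1_B(v)-g(v)|\ge\tfrac12\min(|C\cap B|,|C\setminus B|).\tag{1}$$

Run the walk from $v\in Y'$ without absorption, with both $\kappa^*$-resets and $\theta\mathbf 1_X$-resets. The two rates agree on $Y'$, so we let the two kinds of resets coincide there. Let $\nu$ be an independent $\mathrm{Binomial}(\ell,1/2)$ variable. Then $g(v)$ is the probability that the first $\kappa^*$-reset after the $\nu$-th $\theta\mathbf 1_X$-reset lies in $B$, where the zeroth reset is time zero. That $\kappa^*$-reset comes no later than the $(\ell+1)$-st reset in $Y'$.

Let $\xi_0=v$, let $\xi_1,\xi_2,\dots$ be the locations of the $\kappa^*$-resets, and let $r$ be the index of the $(\ell+1)$-st return of this chain to $Y'$. We have shown that

$$|\mathbf 1_B(v)-g(v)|\le E_v\sum_{i<r}|\mathbf 1_B(\xi_i)-\mathbf 1_B(\xi_{i+1})| .$$

Multiply by $\kappa^*(v)=\theta$ and sum over $v\in Y'$. The chain $\xi$ is irreducible with stationary measure $\kappa^*$. By the cycle formula for stationary measures, one excursion started from $\kappa^*|_{Y'}$ has occupation measure $\kappa^*$, and its endpoint again has measure $\kappa^*|_{Y'}$. The right side therefore sums to $(\ell+1)\Phi(B)$. Using (1) and adding over the rounds, we obtain

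$$\sum_{C\text{ frozen}}\min\big(\kappa^*(C\cap B),\kappa^*(C\setminus B)\big)\le2(\ell+1)J\,\Phi(B).\tag{2}$$

Now let $f$ be real, let $a_C$ be a median of $f$ on $C$, and put $\psi(x)=x|x|$. Integrating (2) over the level sets of $\psi(f)$ gives

$$\sum_C\sum_{v\in C}\kappa^*(v)|\psi(f(v))-\psi(a_C)|\le2(\ell+1)J\sum_{u,v}\mu(u,v)|\psi(f(u))-\psi(f(v))| .$$

For real $x,y$ we have $\frac12(x-y)^2\le|\psi(x)-\psi(y)|\le|x-y|(|x|+|y|)$. Since the mean minimizes squared deviation, the left side is at least $\frac12\|f-\Pi f\|^2_{\kappa^*}$. By Cauchy–Schwarz, the sum on the right is at most $2\|f\|_{\kappa^*}\sqrt{2\mathcal E(f)}$. As $8\sqrt2<12$, this proves the real case. For complex $f$, add the bounds for the real and imaginary parts and use Cauchy–Schwarz again. □

## 3. SAMPLING LONG WALKS

Until Section 3.4, all networks are symmetric. We use the rates

$$\kappa=\kappa^*/(200\Gamma)^2 .$$

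A *query* $(v,t)$, with $t\le T$, runs the walk from $v$ until it has made $t$ jumps within $U$ or is absorbed. Its *outcome* is $(y,t,\text{alive})$ if it makes $t$ such jumps and is then at $y$. The outcome is $(y,j,\text{absorbed})$ if it makes only $j<t$ such jumps and then moves from $y$ to $s$.

For each piece $S$, we form a *child network* $\mathcal N_S$. Contract all vertices outside $S$ into a new sink, merging parallel arcs and dropping loops. Then add $\kappa(u)$ to the weight of both arcs between $u\in S$ and the sink. Absorption in $\mathcal N_S$ thus represents leaving $S$ or being reset. The child is again a network, and it is symmetric if its parent is. We preprocess it recursively, and call a query to it a *fetch*.

We also store a *table*. For an integer $L=O(\Lambda)$ fixed in Section 3.2, it samples the outcome of $(v,t)$ conditioned on at least $L$ resets occurring before the query ends. If $Y$ is empty, no table is needed.

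---

**Algorithm 1** Walk$(\mathcal N,v,t)$

**Input:** A preprocessed network, a start vertex $v$, and a length $t$
**Output:** An outcome of the query $(v,t)$

1. If $t=0$, return $(v,0,\text{alive})$. If $|U|=1$, return $(v,0,\text{absorbed})$.
2. Set $u\leftarrow v$, $j\leftarrow0$, $k\leftarrow0$.
3. While $j<t$:
   - Choose $i$ uniformly from $\{0,\dots,J\}$. Let $S$ be the small region of round $i$ that contains $u$. If there is none, as for $i=0$, let $S=\{u\}$.
   - Fetch $(u,j',\text{status})\leftarrow$ Walk$(\mathcal N_S,u,t-j)$, and add $j'$ to $j$.
   - If the status is "absorbed", choose either a reset, with weight $\kappa(u)$, or a vertex $u'\notin S$, with weight $w(u,u')$.
     - If $u'\in U$, set $u\leftarrow u'$ and add $1$ to $j$.
     - If $u'=s$, return $(u,j,\text{absorbed})$.
     - On a reset, add $1$ to $k$. If $k=L$, return a sample from the table for $(v,t)$.
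4. Return $(u,t,\text{alive})$.

---

The table is consulted with the original pair $(v,t)$, and the simulated position is discarded. Conditioning only on the occurrence of $L$ resets is what gives the table low rank.

### 3.1 Number of Fetches

LEMMA 4. *If the fetches and the table are exact, then Algorithm 1 has exactly the required output distribution, and w.h.p. it makes $\tilde O(1)$ fetches.*

PROOF. By the strong Markov property, we may regard the fetches as reading successive parts of one trajectory, independent of the choices of $i$. If the query ends before the $L$-th reset, we return the outcome of this trajectory. Otherwise we resample the outcome from its conditional law given that the $L$-th reset comes first. This leaves the distribution unchanged.

A $\kappa$-segment arises from $\kappa^*$-segments by keeping each reset with probability $(200\Gamma)^{-2}$. By Proposition 2, its expected cost is at most $5(J+2)(200\Gamma)^2$.

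Fix a segment and a cheapest division of it into intervals. With probability at least $1/(J+1)$, a fetch uses the piece of the current interval, and so reaches or passes the end of that interval. Hence, from any state, the expected number of fetches until the current segment or the query ends is at most some $c=\tilde O(1)$. By Markov's inequality, each block of $2c$ fetches ends a segment or the query with probability at least $1/2$, whatever happened before. Thus $O(L+\Lambda)$ blocks suffice w.h.p. □

### 3.2 Approximating the Table

All matrices in this subsection are indexed by $U$. Let $A(u,v)=w(u,v)$, $D=\mathrm{diag}(d)$, and $K=\mathrm{diag}(\kappa)$. For complex $z$, put

$$M(z)=z(D+K)-A,\qquad Q(z)=zM(z)^{-1}K .$$

For $|z|>1$ we have $Q(z)=\sum_{j\ge0}z^{-j}((D+K)^{-1}A)^j(D+K)^{-1}K$. So the coefficient of $z^{-j}$ in $Q(z)(u,v)$ is the probability that a segment from $u$ makes $j$ jumps and ends with a reset at $v$.

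Let $C_j(v,y)$ be the probability that the walk from $v$ is unabsorbed and at $y$ after $j$ jumps, and that its $L$-th reset precedes its next move. Let $\beta_{v,t}(o)$ be the probability that the query $(v,t)$ has outcome $o$ and sees at least $L$ resets. Then

$$\beta_{v,t}(y,j,\text{absorbed})=C_j(v,y)\frac{w(y,s)}{d(y)},\qquad\beta_{v,t}(y,t,\text{alive})=(C_{t-1}D^{-1}A)(v,y).\tag{3}$$

The table must sample in proportion to $\beta_{v,t}$.

Splitting the walk at its first $L$ resets gives $\sum_jC_jz^{-j-1}=Q(z)^L(zD-A)^{-1}D$. Since $A$ is symmetric and $-D\preceq A\preceq D$, all poles of this rational function lie in $[-1,1]$. Let $\rho=1+1/T$, and let $\gamma$ be the boundary of the rhombus with corners $\pm\rho$ and $\pm\mathrm i\rho/2$. Cauchy's formula gives

$$C_j=\frac1{2\pi\mathrm i}\oint_\gamma z^j\,Q(z)^L(zD-A)^{-1}D\,dz .\tag{4}$$

Take $z\in\gamma$ with $\mathrm{Re}\,z\ge0$, and $\lambda\in[-1,1]$. Unless $z=\rho$, the numbers $\rho-\lambda$ and $\rho-z$ make an angle $\arctan\frac12$. The sine of half this angle exceeds $1/5$, so

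$$|z-\lambda|\ge\tfrac15\big(\rho-\lambda+|\rho-z|\big).\tag{5}$$

Split each frozen cluster according to the two sides of the bipartition. In this subsection, $\Pi$ averages over these at most $2Jb$ parts. Proposition 3 remains true, since refining the partition can only decrease its left side.

LEMMA 5. *For every $z\in\gamma$ and every $f$,*

$$\|Q(z)f\|_\kappa\le10\|f\|_\kappa,\qquad\|Q(z)(I-\Pi)f\|_\kappa\le\tfrac12\|f\|_\kappa .$$

PROOF. Let $\sigma$ be the diagonal matrix equal to $1$ on one side of the bipartition and $-1$ on the other. It commutes with $\Pi$, and $Q(-z)=\sigma Q(z)\sigma$. So we may assume $\mathrm{Re}\,z\ge0$.

Let $g=Q(z)f$, which we may assume is nonzero, and let $h=g^*(D-A)g+\|g\|_\kappa^2$. Apply (5) with $\lambda=g^*Ag/g^*(D+K)g$. Since $M(z)g=zKf$ and $|z|\le2$,

$$\|g\|_\kappa^2\le h\le5|g^*M(z)g|\le10|\langle g,f\rangle_\kappa| .\tag{6}$$

This proves the first bound.

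Extend $g$ by $g(s)=0$. By symmetry of $\mathcal L$,

$$\mathcal E(g)=\min_x\big(x^*\mathcal Lx+\|g-x\|^2_{\kappa^*}\big)\le g^*\mathcal Lg=g^*(D-A)g .$$

Proposition 3 and the definition of $\kappa$ now give

$$\|g-\Pi g\|_\kappa^2\le\tfrac1{200}\|g\|_\kappa\sqrt{g^*(D-A)g}\le h/400 .$$

If $\Pi f=0$, then $\langle g,f\rangle_\kappa=\langle g-\Pi g,f\rangle_\kappa$, so (6) gives $h\le\frac12\sqrt h\,\|f\|_\kappa$. Hence $\|g\|_\kappa\le\sqrt h\le\frac12\|f\|_\kappa$. Applying this to $(I-\Pi)f$ proves the second bound. □

We need two numerical facts, proved in Appendix B.

LEMMA 6. *(a) For $z\in\gamma$, systems in $M(z)$ and in $zD-A$ can be solved w.h.p. with negligible error in $\tilde O(\mathrm{vol}(U))$ time.*

*(b) We can compute $\tilde O(1)$ points $z_i\in\gamma$ and weights $\omega_i$, with $\sum_i|\omega_i|\le2$, such that for all $0\le j\le T$ the matrix $\sum_i\omega_iz_i^jQ(z_i)^L(z_iD-A)^{-1}D$ differs negligibly from $C_j$ in every entry.*

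PROPOSITION 7. *For a suitable $L=O(\Lambda)$, we can build the table w.h.p. in $\tilde O(b\,\mathrm{vol}(U))$ time. It answers any $(v,t)$ in $\tilde O(b)$ time, and its total variation error multiplied by $\|\beta_{v,t}\|_1$ is negligible.*

PROOF. For $Q=Q(z_i)$, telescoping gives

$$Q^L=(Q(I-\Pi))^L+\sum_{a=0}^{L-1}(Q(I-\Pi))^a\,Q\,\Pi\,Q^{L-1-a}.\tag{7}$$

The matrix $Q$ has entries of size $N^{O(1)}$, and its columns outside $Y$ vanish. By Lemma 5, the first term of (7) therefore has entries of size at most $N^{O(1)}2^{-L}$. Also $|z_i|^j\le e$, and $(z_iD-A)^{-1}D$ has entries of size $N^{O(1)}$. So for a large enough $L=O(\Lambda)$, dropping this term changes the sum in Lemma 6(b) negligibly.

The matrix $\Pi$ is an explicit sum of at most $2Jb$ matrices of rank one. We thus obtain $r=\tilde O(b)$ pairs of vectors $p_k,q_k$ and numbers $\zeta_k\in\gamma$ such that, with negligible error,

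$$C_j(v,y)\approx\mathrm{Re}\sum_{k=1}^rp_k(v)\,\zeta_k^{\,j}\,q_k(y)\qquad(0\le j\le T).\tag{8}$$

Each vector takes $O(L)$ solves from Lemma 6(a). These matrices equal their transposes, so row vectors are handled in the same way. All partial products have norm at most $10^LN^{O(1)}=N^{O(1)}$, so sufficiently accurate solves keep the error negligible.

Substituting (8) into (3) gives a real vector $\tilde\beta$ whose $\ell_1$ distance $\eta$ from $\beta=\beta_{v,t}$ is negligible. Order $U$, and store the prefix sums of the vectors $q_k(y)w(y,s)/d(y)$ and $q_k^\top D^{-1}A$. Sums over $j$ are geometric series. We can therefore sum $\tilde\beta$ over any interval of times and any interval of vertices in $\tilde O(b)$ time.

To sample, descend a binary tree of depth $O(\Lambda)$ that splits first by status, then by time, then by vertex. At each node, choose a child in proportion to the positive part of its $\tilde\beta$-mass, and uniformly if both positive parts vanish.

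Suppose the children have true masses $x,y$ and positive parts $\tilde x,\tilde y$, and we choose the first with probability $\pi$. Then

$$|x-\pi(x+y)|=|(1-\pi)(x-\tilde x)-\pi(y-\tilde y)|\le|x-\tilde x|+|y-\tilde y| .$$

The right side sums to at most $\eta$ over each level of the tree. Coupling with the exact descent bounds the total variation error by $O(\Lambda\eta)/\|\beta\|_1$. □

### 3.3 Total Running Time

THEOREM 8. *A symmetric network with $O(m)$ arcs can be preprocessed in time $mF$ so that, w.h.p., every query $(v,t)$ with $t\le T$ is answered in time $F$ with negligible total variation error.*

PROOF. Take $b=2\exp(\sqrt{\log m\log\Lambda})$. Every child has a single non-sink vertex or at most a $1/b$ fraction of its parent's volume. The recursion therefore has depth $h=O(1+\log m/\log b)$. Each level adds at most $\Theta$ to the degree of a non-sink vertex, and each nonzero rate is at least $\Lambda^{-O(1)}$. So the weight bounds of Section 2.1 hold throughout.

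The children of a network have total volume at most $(J+1)\mathrm{vol}(U)$. Its rates, its table, and the arrays for the weighted choices in Algorithm 1 take $\tilde O(b\,\mathrm{vol}(U))$ time. Total preprocessing is $\tilde O(mb(J+1)^h)\le mF$. By a union bound, all constructions succeed w.h.p.

We stop any call that exceeds the fetch bound of Lemma 4, and return an arbitrary outcome. A query then causes at most $\Lambda^{O(h)}$ calls, and takes time $b\Lambda^{O(h)}\le F$.

A call with exact fetches consults its table with probability at most $\|\beta_{v,t}\|_1$. By Lemma 4 and Proposition 7, its error is negligible. Replacing the exact fetches by the recursive ones adds at most $\tilde O(1)$ times the largest error of a child. Over all levels, errors grow by a factor $\Lambda^{O(h)}=N^{o(1)}$, and so remain negligible. □

THEOREM 9. *Given an undirected graph, $T$ and $\delta$, we can build in time $mF$ a data structure that has the following property with probability at least $1-\delta$. For every vertex $v$ and integer $0\le t\le T$, a query takes time $F$ and returns a vertex whose law is within total variation distance $\delta$ of $P^t(v,\cdot)$. Queries use independent randomness and leave the structure unchanged.*

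PROOF. Let $U$ consist of two copies $(u,0)$ and $(u,1)$ of each vertex. Join $(u,i)$ to $(u',1-i)$ with weight $\lceil2T/\delta\rceil\,w(u,u')$. Join every vertex of $U$ to $s$ with weight $1$. Absorption then occurs at rate $1$, so this is a symmetric network.

Until absorption, its jumps project to the walk on the input graph. Absorption occurs within the first $T$ moves with probability at most $\delta/2$. Apply Theorem 8 to the query $((v,0),t)$, and project the vertex returned. □

REMARK 1. *Theorem 9 moves a walk forward. It does not sample an intermediate position conditioned on a later position that has already been reported. We also do not know whether $F$ can be made polylogarithmic.*

### 3.4 Extension to Directed Chains

Symmetry was needed to keep track of the number of jumps. If we ask only where the walk is absorbed, it can be dropped.

THEOREM 10. *Let $Z$ be a set of vertices in a weighted digraph, reached from every vertex in at most $\tau\le N$ steps in expectation. Given $\tau$, the bounds and guarantees of Theorem 9 hold for sampling the arc by which the walk from a given $v\notin Z$ first enters $Z$.*

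PROOF. First consider an arbitrary network. Run Algorithm 1 with $\kappa=\kappa^*$ and $t=\infty$, without counting jumps. Lemma 4 is unchanged. The table must now represent $Q^LH$, where

$$Q=(D+K-A)^{-1}K,\qquad H=(D-A)^{-1}\mathrm{diag}(w(\cdot,s)).$$

For real $f$ and $g=Qf$, we have $\langle g,f\rangle_\kappa=g^\top(D-A)g+\|g\|_\kappa^2\ge\|g\|_\kappa^2$, because in-weights equal out-weights. In particular $\|Q\|_\kappa\le1$.

Put $\mu'(u,v)=\kappa(u)Q(u,v)$. Absorption only removes trajectories, so $0\le\mu'\le\mu$. Hence

$$\|f\|_\kappa^2-\langle Qf,f\rangle_\kappa=\tfrac12\sum_{u,v}\mu'(u,v)(f(u)-f(v))^2+\tfrac12\sum_{u,v}(\mu-\mu')(u,v)\big(f(u)^2+f(v)^2\big)\ge\tfrac12\mathcal E(f).$$

Let $\Pi$ be as in Section 2.3. If $\Pi f=0$, Proposition 3 gives $\mathcal E(f)\ge\|f\|_\kappa^2/\Gamma^2$. Therefore $\|Q(I-\Pi)\|_\kappa^2\le1-1/(2\Gamma^2)$.

With $L=O(\Gamma^2\Lambda)$, identity (7) now expresses $Q^LH$, up to negligible error, as a sum of $\tilde O(b)$ matrices of rank one. The solver computes them, and we sample from a row as in Proposition 7. The proof of Theorem 8 then applies as written.

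It remains to turn the input into a network. Delete loops and arcs leaving $Z$, contract $Z$ to $s$, and multiply all weights by $\lceil\tau\rceil$. The expected absorption time is now at most $1$, so $M=D-A$ satisfies $M^{-1}\ge0$ and $\|M^{-1}\|_\infty\le1$.

Use the solver to approximate $a\mathbf 1^\top M^{-1}$ for a large enough $a=N^{O(1)}$, and round the result to an integer vector $x^\top$. Rounding changes $x^\top M$ by an amount bounded independently of $a$, so $x^\top M$ is entrywise positive. Then $x$ is positive as well.

Multiply the arcs leaving each $u$ by $x_u$, and add an arc from $s$ to each $v$ with weight $(x^\top M)_v$. In-weights now equal out-weights, jump probabilities are unchanged, and absorption is no slower. This is a network. After sampling the last vertex before absorption, choose one of its original arcs into $Z$ in proportion to weight. □

## 4. APPROXIMATING THE COVER TIME

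Throughout this section the graph is connected and undirected. We simulate a walk until it has visited every vertex, skipping over visited regions as in [16, 17]. Theorem 8 tells us both where each skip ends and how many steps it took.

THEOREM 11. *For any start vertex, the first-visit times of all vertices can be sampled jointly, within total variation distance $\delta$, in time $mF$.*

PROOF. Give each edge $e$ length $1/w_e$. For any $\Delta$, region growing [13] finds, in $\tilde O(m)$ time, a partition into parts of diameter at most $\Delta$ whose crossing edges have total weight $O(m\Lambda/\Delta)$. Take such a partition $\mathcal P_i$ for $\Delta_i=2^i/W$, for $i=0,1,\dots$ until $\Delta_i\ge n$. We may take the first partition to consist of single vertices and the last to have one part.

For each proper part $S$, build a network from two copies of $S$, joined by the edges of $S$ as in Theorem 9 but with their original weights. Join each copy of $u$ to the sink with the total weight from $u$ to the complement of $S$. The expected time spent at any vertex before leaving $S$ is at most its effective resistance to the complement, which is at most $n$. Multiplying all weights by $n^2$ therefore gives a symmetric network.

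Preprocess all these networks by Theorem 8, in total time $mF$. By Markov's inequality, some $T=(mW/\delta)^{O(1)}$ makes the probability of remaining in a part for $T$ steps smaller than any prescribed inverse polynomial in $mW/\delta$.

At the current vertex $v$, find the largest $i$ for which the part of $\mathcal P_i$ containing $v$ is fully visited. A counter for each part supports this. Query that part to obtain the last vertex $u$ and the number $j$ of internal steps. Choose an edge from $u$ leaving the part, in proportion to weight, and advance the clock by $j+1$. No first visit is skipped.

To count queries, view the true walk in continuous time. For each oriented edge $e$ out of $u$, let its traversals be the points of an independent Poisson process of rate $w_e$, indexed by the time spent at $u$. If the walk reaches $u$ before $x$, the time it spends at $u$ before visiting $x$ is exponential. Its mean is the effective resistance between them, which is at most $\mathrm{dist}(u,x)$. So w.h.p. this time is $O(\Lambda\,\mathrm{dist}(u,x))$ for all pairs.

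Suppose a query at level $i$ ends with an edge $e$ out of $u$. By maximality of $i$, some vertex within distance $\Delta_i+\Delta_{i+1}=3\Delta_i$ of $u$ is unvisited just before this traversal. The traversal is therefore a point of the process of $e$ in a fixed initial interval of length $O(\Lambda\Delta_i)$. Summed over the edges crossing $\mathcal P_i$, the number of such points is Poisson with mean $O(m\Lambda^2)$.

There are $O(\Lambda)$ levels, so w.h.p. $\tilde O(m)$ queries suffice. We stop at this bound and add up the errors. □

Let $t_{\rm cov}$ be the maximum, over start vertices, of the expected number of steps needed to visit all vertices.

COROLLARY 12. *For $0<\epsilon<1$, we can approximate $t_{\rm cov}$ within a factor $1\pm\epsilon$, with probability at least $1-\delta$, in time $2^{O(1/\epsilon)}mF$.*

PROOF. We use two known facts. First, after $\tilde O(m)$ preprocessing, any commute time can be estimated within a factor $2$ in $\tilde O(1)$ time [21]. Second, if $k$ vertices have pairwise commute times at least $r$, then $t_{\rm cov}=\Omega(r\log k)$ [15]; see also [11] for weighted graphs.

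Choose $k=\min(n,2^{O(1/\epsilon)})$ vertices greedily, each farthest in estimated commute time from those already chosen. Let $r$ be the largest commute time from a vertex to its nearest chosen vertex. The chosen vertices have pairwise commute times $\Omega(r)$, so for a suitable constant in $k$ we have $r\le\epsilon t_{\rm cov}/2$.

The expected cover time from $v$ is at most that from $u$ plus their commute time. Hence some chosen vertex has expected cover time at least $(1-\epsilon/2)t_{\rm cov}$.

From any start, each block of $\lceil2t_{\rm cov}\rceil$ steps covers the graph with probability at least $1/2$. So the time to cover has second moment $O(t_{\rm cov}^2)$. A median of means of $\tilde O(\epsilon^{-2})$ samples from Theorem 11, each drawn with suitably reduced error, estimates each of the $k$ expectations within $\epsilon t_{\rm cov}/2$. We return the largest estimate. □

# APPENDIX

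## A. PROOF OF LEMMA 1

Write $p_v=R^\ell(v,\cdot)$ and $p'_v=R^{\ell+1}(v,\cdot)$. Let $Z_0,Z_1,\dots$ be the chain $R$ started from its stationary distribution, which is uniform on $X$. Put $h_i=H(Z_i\mid Z_0)$, where $H$ denotes entropy.

The increment $h_{i+1}-h_i=I(Z_1;Z_{i+1}\mid Z_0)$ is nonincreasing in $i$ by data processing, and $h_i\le\ln|X|$. Hence

$$\frac1{|X|}\sum_{v,u}R(v,u)\,\mathrm{KL}(p_u\,\|\,p'_v)=h_{\ell+1}-h_\ell\le\frac{\ln|X|}{\ell}.$$

By Pinsker's and Jensen's inequalities, the same average of $\|p_u-p'_v\|_1$ is at most $a=\sqrt{2\ln|X|/\ell}$. Since $R=(I+Q)/2$, the triangle inequality gives

$$\frac1{|X|}\sum_{v,u}Q(v,u)\|p_u-p_v\|_1\le2a .\tag{9}$$

*Clusters.* Draw $q=O(\Lambda)$ vectors $g_i$ with independent standard Cauchy entries. W.h.p. these entries have size $N^{O(1)}$. Compute $y_i=R^\ell g_i$ with negligible entrywise error $\eta$. Draw independent uniform shifts $s_i\in[0,1)$, and group the vertices of $X$ by the tuple $(\lfloor y_i(v)+s_i\rfloor)_{i\le q}$.

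Suppose $\|p_u-p_v\|_1=x$. The exact difference $y_i(u)-y_i(v)$ is distributed as $x\chi$, with $\chi$ standard Cauchy. If $x>1$, each coordinate separates the pair with probability at least $\Pr[|\chi|>2]>1/4$. A union bound proves (a).

For any $x$, a coordinate separates the pair with probability at most $E\min(1,x|\chi|)+2\eta\le\sqrt{2x}+2\eta$, because $E\sqrt{|\chi|}=\sqrt2$. Let $C(v)$ be the cluster of $v$. By (9) and Jensen's inequality,

$$E\Big[\frac1{|X|}\sum_vQ(v,X\setminus C(v))\Big]\le2q(\sqrt a+\eta).\tag{10}$$

*Regions.* Name the clusters by distinct strings of $r=O(\Lambda)$ bits. Let $f_i(v)$ be the $i$-th bit of the name of $C(v)$. Compute each $Qf_i$ on all of $U$ with error $\eta$. Let $S_C$ consist of the vertices at which these $r$ values round to the name of $C$. The regions are disjoint, and $S_C$ contains every $u\in U$ with $Q(u,C)\ge2/3$.

*Stable vertices.* For $v\in X$, let $e(v)=\sum_i|Qf_i(v)-f_i(v)|$. This lies between $Q(v,X\setminus C(v))$ and $r$ times that quantity. Declare $v$ stable if the computed value of $e(v)$ is at most $\epsilon/4$. With $r\eta\le\epsilon/12$, every stable vertex has $e(v)\le\epsilon/3$, and every vertex with $e(v)\le\epsilon/6$ is stable.

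Choose $\ell=\tilde O(1)$ so that $2rq(\sqrt a+\eta)\le\epsilon/24$. By (10), the expected fraction of unstable vertices is at most $1/4$. So at least half the vertices are stable with probability at least $1/2$. If not, we repeat, and $O(\Lambda)$ attempts suffice w.h.p.

Finally, let $v\in C$ be stable. From any vertex of $U\setminus S_C$, the next reset is outside $C$ with probability more than $1/3$. By the strong Markov property, the walk from $v$ visits such a vertex before its first reset with probability at most $3Q(v,X\setminus C)\le\epsilon$. This proves (b). The whole procedure uses $\tilde O(1)$ applications of $Q$. □

## B. PROOF OF LEMMA 6

(a) Since $M(-z)=-\sigma M(z)\sigma$, we may assume $\mathrm{Re}\,z\ge0$. Let

$$M_0=(\rho+|\rho-z|)(D+K)-A .$$

This real matrix is positive definite, and the solver applies to it. Consider

$$B=M_0^{-1}M(\bar z)M_0^{-1}M(z).$$

It is diagonal in a $(D+K)$-orthonormal eigenbasis of $(D+K)^{-1}A$. On an eigenvector with eigenvalue $\lambda\in[-1,1]$, it acts as $|z-\lambda|^2/(\rho-\lambda+|\rho-z|)^2$. By (5) and the triangle inequality, this lies in $[1/25,1]$. Therefore

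$$M(z)^{-1}=\sum_{k\ge0}(I-B)^k\,M_0^{-1}M(\bar z)M_0^{-1},$$

and $O(\Lambda)$ terms give negligible error. The same argument with $K=0$ handles $zD-A$.

(b) By the symmetry of $\gamma$, it is enough to describe the rule on the side $z(x)=\rho(1-x+\mathrm ix/2)$, for $0\le x\le1$. On this side $|z(x)|\le\rho(1-3x/8)$. By (5), the distance from $z(x)$ to $[-1,1]$ is at least $(x+1/T)/5$.

Consider the disc of radius $(x+1/T)/12$ about $z(x)$. Its points have modulus at most $1+2/T$, and distance at least $1/(12T)$ from $[-1,1]$. So for $0\le j\le T$, the integrand of (4) is analytic on the disc, with entries of size at most $N^{O(L)}$.

Divide the side into $O(\log(2T))$ intervals, each no longer than the radius of the disc at its midpoint. On each interval, the Taylor polynomial of degree $2k-1$ about the midpoint approximates the integrand within $N^{O(L)}4^{-k}$. The $k$-point Gauss–Legendre rule integrates that polynomial exactly and has positive weights. Its error is thus at most $N^{O(L)}4^{-k}$, which is negligible for some $k=O(L\Lambda)$.

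The nodes and weights do not depend on $j$. There are $\tilde O(1)$ of them, and $\sum_i|\omega_i|$ equals the length of $\gamma$ divided by $2\pi$, which is at most $2$. □
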